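\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Ex}{Example}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Hr}{\overline{H}{}^1}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}

\title{A Stallings Theorem for Discrete Series, and a Converse to the Theorems of Delorme and Nebbia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the compactly generated unimodular groups with positive first $L^2$-Betti number that have only finitely many irreducible unitary representations with non-zero reduced 1-cohomology. Modulo a compact normal subgroup, they are $\PSL_2(\R)$, $\PGL_2(\R)$, and the non-compact boundary-transitive automorphism groups of thick locally finite trees. For sofic totally disconnected groups a single representation already produces a tree: the 1-cohomology of any discrete series comes, through Chiswell's Mayer-Vietoris sequence, from a graph of groups with compact open edge groups. In particular it vanishes if the group has one end.
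\end{abstract}

\section{Introduction}

\subsection{1-cohomology of irreducible representations}

All locally compact groups in this paper are second countable. For such a group $G$, let $\hat G_1$ be the set of classes of irreducible unitary $G$-modules $M$ whose reduced cohomology $\Hr(G,M)$ is non-zero. For compactly generated $G$, Shalom \cite{Sh} showed that $\hat G_1$ is empty exactly when $G$ has Property (T).

There are two classical cases in which $\hat G_1$ is a non-empty finite set of square-integrable representations. For $\PSL_2(\R)$ it has two elements, by Delorme's classification \cite{De}. For a closed, non-compact, boundary-transitive group of tree automorphisms it has one element. This is a theorem of Nebbia \cite{Ne}, which Fern\'os and Valette \cite{FV} derived from the Mayer-Vietoris sequence. In both cases $\Hr(G,L^2(G))\neq0$. Equivalently, the first $L^2$-Betti number $\beta^1(G)$ of \cite{Pe,KPV} is positive.

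Our first result says that there are no other cases. We write $G^\circ$ for the identity component of $G$. Soficity is defined in Section \ref{Sofic}.

\begin{Thm}\label{converse}
Let $G$ be a compactly generated, unimodular, locally compact group with $\beta^1(G)>0$. The following are equivalent:
\begin{enumerate}
\item[a)] $\hat G_1$ is finite;
\item[b)] for some compact normal subgroup $W$, the group $G/W$ is isomorphic to $\PSL_2(\R)$, to $\PGL_2(\R)$, or to a closed non-compact subgroup of $\Aut(\cT)$ acting transitively on $\partial\cT$, where $\cT$ is a regular or bi-regular tree with finite valencies at least $3$.
\end{enumerate}
If $G/G^\circ$ is sofic, or if $G$ splits over a compact open subgroup, these are also equivalent to:
\begin{enumerate}
\item[c)] $\hat G_1$ is countable.
\end{enumerate}
\end{Thm}

Here $G$ \emph{splits} over $C$ if it is an HNN-extension or a non-trivial amalgamated product over $C$. The groups $SO(n,1)$ with $n\geq3$ show that the assumption $\beta^1(G)>0$ is needed.

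The closest earlier results are those of Houdayer and Raum \cite{HR} and of Caprace, Kalantar and Monod \cite{CKM}, who deduce transitivity properties from the type I condition. They start from a given action on a tree or a hyperbolic space, and their assumption concerns the whole unitary dual. In Theorem \ref{converse} the tree, or the hyperbolic plane, is part of the conclusion.

\subsection{Discrete series and Chiswell's sequence}

Let $G$ act without inversion on a tree, and let $M$ be a unitary $G$-module. Chiswell's exact sequence \cite{Ch}, extended to topological groups in \cite{FV}, contains the segment
\begin{equation}\label{MV}
\prod_{v}M^{G_v}\stackrel{\iota}{\longrightarrow}\prod_{e}M^{G_e}\stackrel{\partial}{\longrightarrow}H^1(G,M)\longrightarrow\prod_v H^1(G_v,M),
\end{equation}
where $v$ and $e$ run over the vertices and edges of the quotient graph. An element $\omega$ of the second term is an equivariant $M$-valued 1-form on the tree. Up to sign, $\partial\omega$ is the class of $g\mapsto\int_{v_0}^{gv_0}\omega$. If the vertex groups have Property (T) then $\partial$ is onto, which is the starting point of \cite{FV}.

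A \emph{discrete series} of $G$ is an irreducible unitary $G$-module that embeds in $L^2(G)$. For such a module we show that a tree with $\partial$ onto exists automatically.

\begin{Thm}\label{stallings}
Let $G$ be a compactly generated, unimodular, totally disconnected, sofic locally compact group, and let $M$ be a discrete series of $G$. Then $G$ acts without inversion on a tree, with finite quotient graph and compact open edge stabilizers, in such a way that
$$\partial:\prod_e M^{G_e}\longrightarrow H^1(G,M)$$
is onto. If $H^1(G,M)\neq 0$, then $G$ splits over a compact open subgroup.
\end{Thm}

\begin{Cor}\label{general}
Let $G$ be a compactly generated, unimodular, locally compact group with $G/G^\circ$ sofic. If $\hat G_1$ contains a discrete series, then either $G$ splits over a compact open subgroup, or $G$ is $\PSL_2(\R)$ or $\PGL_2(\R)$ modulo a compact normal subgroup.
\end{Cor}

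For buildings of large thickness, Davis, Dymara, Januszkiewicz and Okun \cite{DDJO} showed that $L^2$-cohomology is governed by cohomology with compact supports. Theorem \ref{stallings} is a statement of the same kind in degree one, with no building and no assumption of thickness. The next result supplies the thickness.

\begin{Thm}\label{summable}
Let $G$ be a unimodular, totally disconnected, sofic locally compact group, $U$ a compact open subgroup, and $M$ a discrete series. For all $u,v\in M^U$,
$$\sum_{UgU\in U\backslash G/U}|\langle gv,u\rangle|<\infty .$$
\end{Thm}

The equivalence of (a) and (b) in Theorem \ref{converse} is unconditional. Soficity enters only through Theorem \ref{summable}, and we do not know whether it can be removed.

Section \ref{Prelim} sets up cocycles and Hecke operators. Theorem \ref{summable} is proved in Section \ref{Coeff}, by Diophantine methods due to L\"uck \cite{Lu} and Thom \cite{Th}. In Section \ref{PfStallings} we deduce Theorem \ref{stallings} by cutting a graph along level sets. Section \ref{Betti} relates $\hat G_1$ to harmonic functions of finite energy. Section \ref{Large} treats groups that split and completes the proof of Theorem \ref{converse}.

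\section{Preliminaries}\label{Prelim}

In this section $G$ is unimodular and totally disconnected. A unitary $G$-module $M$ is \emph{admissible} if $\dim M^U<\infty$ for every compact open subgroup $U$.

\subsection{Cocycles and energy}

Suppose that $G$ is compactly generated, and let $K$ be any compact open subgroup. There is a connected, locally finite, $G$-invariant graph $X$ with vertex set $V=G/K$, called a Cayley-Abels graph (see \cite{KM}). Let $o$ be the vertex $K$, and let $E$ be the set of oriented edges. Let $K_1$ be the pointwise stabilizer of $o$ and its neighbours.

For $f:V\to\CC$ put $df(x,y)=f(y)-f(x)$. We say that $f$ has \emph{finite energy} if $df\in\ell^2(E)$. By unimodularity, for $(x,y)\in E$,
\begin{equation}\label{energy}
\int_G|f(\gamma^{-1}y)-f(\gamma^{-1}x)|^2\,d\gamma=\vol(G_x\cap G_y)\sum_{e\in G\cdot(x,y)}|df(e)|^2 .
\end{equation}

A \emph{cut} is a subset $S\neq\emptyset,V$ of $V$ that is joined to its complement by finitely many edges. These edges determine $S$ up to complementation. So there are countably many cuts, and the stabilizer $G_S$ of a cut is compact and open.

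For a unitary $G$-module $M$, let $Z(M)$ be the space of maps $b:V\to M$ with
$$b(gx)=g\,b(x)+b(go)\qquad(g\in G,\ x\in V).$$
Through $g\mapsto b(go)$, this is the space of 1-cocycles vanishing on $K$. Since $K$ is compact, $Z(M)$ maps onto $H^1(G,M)$. An element of $Z(M)$ is determined by its values at the neighbours of $o$, and these lie in $M^{K_1}$. Hence $Z(M)$ is finite-dimensional when $M$ is admissible.

\subsection{Hecke operators}\label{Hecke}

Let $U$ be a compact open subgroup. Let $R_U$ be the ring of $G$-invariant integer matrices indexed by $G/U$ that have finitely many non-zero entries in each row. It has a basis $(T_w)$ indexed by $w\in U\backslash G/U$, where $T_w(gU,hU)$ is $1$ if $g^{-1}h\in w$ and $0$ otherwise. Put $N_w=|w/U|$.

The weak closure $\cN$ of $\CC\otimes R_U$ is the commutant of $G$ on $\ell^2(G/U)$. As $G$ is unimodular, $\tau(T)=T(U,U)$ is a faithful normal tracial state on $\cN$. The elements $T_w/\sqrt{N_w}$ form an orthonormal basis of $L^2(\cN,\tau)$. For self-adjoint $C\in\cN$ we denote by $\mu_C$ its spectral measure with respect to $\tau$.

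Let $M$ be an irreducible unitary $G$-module with $M^U\neq0$. The formula
$$\rho(T)v=\sum_{gU\in G/U}T(U,gU)\,gv$$
defines an irreducible $*$-representation of $\CC\otimes R_U$ on $M^U$, which determines $M$. For $g\in w$ and $u,v\in M^U$ we have
\begin{equation}\label{coefficient}
\langle\rho(T_w)v,u\rangle=N_w\langle gv,u\rangle .
\end{equation}

Suppose that $M$ is a discrete series, and fix $u\neq0$ in $M$. By Schur orthogonality, $v\mapsto(gU\mapsto\langle gv,u\rangle)$ is a multiple of an isometry from $M^U$ into $\ell^2(G/U)$. It intertwines $\rho(T)$ with $T$. So $\rho$ extends to a normal representation of $\cN$, and $B(M^U)$ is a direct summand of $\cN$. Since $\cN$ is finite, $\dim M^U<\infty$. Thus \emph{discrete series are admissible}.

Let $d>0$ be the trace of a minimal projection of that summand. For self-adjoint $C\in\cN$,
\begin{equation}\label{atom}
\mu_C(\{\lambda\})\geq d\quad\text{for every eigenvalue $\lambda$ of $\rho(C)$.}
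\end{equation}

\subsection{Sofic groups}\label{Sofic}

A symmetric matrix $C\in R_U$ describes a $G$-invariant, locally finite graph on $G/U$ with integer weights, loops being allowed.

\begin{Def}
The group $G$ is \emph{sofic} if, for all $U$ and all symmetric $C\in R_U$, this weighted graph is a Benjamini-Schramm limit of finite graphs with integer weights, whose degrees and weights are uniformly bounded.
\end{Def}

This is soficity of networks in the sense of Aldous and Lyons \cite{AL}; compare \cite{BB}. It holds if $G$ has a sofic cocompact lattice $\Gamma$, for instance a residually finite one. Indeed $G/U$ is then a finite union of orbits $\Gamma/F_i$ with $F_i$ finite, and the finite graphs are obtained from a sofic approximation of $\Gamma$ by taking the $F_i$-orbits as vertices. This covers semisimple $p$-adic groups, automorphism groups of locally finite regular right-angled buildings, and the automorphism group of any locally finite Cayley graph of a sofic group.

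\section{On the coefficients of discrete series}\label{Coeff}

In this section $G$, $U$ and $M$ are as in Theorem \ref{summable}, with $M^U\neq0$. For group rings, the following lemma is due to L\"uck \cite{Lu} and Thom \cite{Th}, and their proofs carry over.

\begin{Lem}\label{diophantine}
Let $C\in R_U$ be symmetric.
\begin{enumerate}
\item[i)] For $0<\varepsilon<1$ we have $\mu_C(\{0<|t|<\varepsilon\})\leq \log^+\|C\|/\log(1/\varepsilon)$.
\item[ii)] If an algebraic number $\lambda$ is an atom of $\mu_C$, then it is an algebraic integer, and all its Galois conjugates are atoms of the same mass.
\end{enumerate}
\end{Lem}

\begin{proof}
The moment $\tau(C^k)$ counts closed walks of length $k$ with their weights. So soficity gives symmetric integer matrices $C_n$, of bounded norm, whose normalized eigenvalue distributions $\mu_n$ converge weakly to $\mu_C$. For $Q\in\Z[t]$, the product of the non-zero eigenvalues of $Q(C_n)$ is a non-zero integer. Hence
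\begin{equation}\label{logbound}
\mu_n(\{0<|Q|<\varepsilon\})\,\log(1/\varepsilon)\leq\int\log^+|Q|\,d\mu_n .
\end{equation}
Taking $Q(t)=t$ and letting $n\to\infty$ proves (i).

For (ii), let $Q$ be irreducible with $Q(\lambda)=0$. By (\ref{logbound}), small punctured neighbourhoods of a real root $\lambda'$ of $Q$ have small $\mu_n$-measure, uniformly in $n$. Therefore $\mu_n(\{\lambda'\})\to\mu_C(\{\lambda'\})$. In particular $\lambda$ is an eigenvalue of $C_n$ for large $n$. So it is an algebraic integer, and its conjugates are eigenvalues of $C_n$ with the same multiplicity. Let $n\to\infty$.
\end{proof}

\begin{Lem}\label{rank}
The abelian group $\rho(R_U)$ has finite rank.
\end{Lem}

\begin{proof}
Apply Lemma \ref{diophantine}(i) and (\ref{atom}) to $C=T^*T$. We get
\begin{equation}\label{liouville}
\|\rho(T)\|\geq\max(1,\|T\|)^{-1/d}\qquad\text{if }T\in R_U\text{ and }\rho(T)\neq0 .
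\end{equation}
Let $k$ be the real dimension of $B(M^U)$. Suppose that $T_1,\dots,T_n\in R_U$ have $\Z$-independent images under $\rho$. For an integer $H\geq1$, consider the $(H+1)^n$ sums $\sum a_iT_i$ with integers $0\leq a_i\leq H$. Their images lie in a ball of radius $O(H)$ in $\R^k$, so two of the images are at distance $O(H^{1-n/k})$. The difference $T$ of the two sums satisfies $\rho(T)\neq0$ and $\|T\|=O(H)$. Letting $H\to\infty$ in (\ref{liouville}) gives $n\leq k(1+1/d)$.
\end{proof}

Let $I=\{T\in R_U:\rho(T)=0\}$. The weak closure of the complex span of $I$ is a two-sided ideal of $\cN$. So it equals $\cN(1-z)$ for a central projection $z$, and $\rho(z)=1$. The group $R_Uz$ is a quotient of $R_U/I$. By Lemma \ref{rank}, \emph{the algebra $\cN z$ is finite-dimensional}. On this algebra the bound (\ref{liouville}) becomes uniform.

\begin{Prop}\label{gap}
If $T\in R_U$ and $\rho(T)\neq0$, then $\|Tz\|\geq1$.
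\end{Prop}

\begin{proof}
Put $A=T^*T$, and let $\lambda>0$ be an eigenvalue of $\rho(A)$. By Lemma \ref{rank} the powers of $\rho(A)$ are dependent over $\Z$, so $\lambda$ is algebraic. By (\ref{atom}) and Lemma \ref{diophantine}(ii), it is an algebraic integer whose conjugates are all positive. So its largest conjugate $\lambda'$ is at least $1$.

Enumerate $I$ as $S_1,S_2,\dots$, and put $B_n=n\sum_{i\leq n}S_i^*S_i\in I$. As $\rho(A-B_n)=\rho(A)$, the number $\lambda$ is an atom of $\mu_{A-B_n}$ of mass at least $d$. By Lemma \ref{diophantine}(ii), so is $\lambda'$. Let $p_n\in\cN$ be the spectral projection of $A-B_n$ at $\lambda'$. Then
$$\tau(p_n)\geq d,\qquad \tau(Ap_n)=\lambda'\tau(p_n)+\tau(B_np_n).$$
Both terms on the right are non-negative. Hence $\tau(Ap_n)\geq\tau(p_n)$, and $\tau(S_i^*S_ip_n)\leq\|A\|/n$ for $i\leq n$.

Let $y\geq0$ be a weak-$*$ cluster point of $(p_n)$. Then $\tau(Ay)\geq\tau(y)\geq d$, and $\tau(S_i^*S_iy)=0$ for all $i$. As $\tau$ is faithful, $S_iy=0$ for all $i$, which means that $y=zy$. Finally
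$$0<\tau(y)\leq\tau(Azy)\leq\|Az\|\,\tau(y)=\|Tz\|^2\,\tau(y).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{summable}]
Let $y_1,\dots,y_r$ be an orthonormal basis of $\cN z$ in $L^2(\cN,\tau)$. By Parseval's identity,
$$\sum_w\frac{\|T_wz\|_2^2}{N_w}=\sum_{j=1}^r\sum_w\frac{|\tau(y_j^*T_w)|^2}{N_w}=r .$$
All norms on $\cN z$ are equivalent, so $\sum_w\|T_wz\|^2/N_w<\infty$. If $\rho(T_w)\neq0$, then Proposition \ref{gap} gives $\|\rho(T_w)\|\leq\|T_wz\|\leq\|T_wz\|^2$. Hence $\sum_w\|\rho(T_w)\|/N_w<\infty$, and we conclude by (\ref{coefficient}).
\end{proof}

\section{Proof of Theorem \ref{stallings} and an example}\label{PfStallings}

Let $G$ and $M$ be as in Theorem \ref{stallings}. Choose $K$ so small that $M^K$ contains a vector $u\neq0$.

\subsection{Cocycles from cuts}

The map $m\mapsto(\gamma\mapsto\langle m,\gamma u\rangle)$ is bounded from $M$ to $L^2(G)$. Its adjoint is the weak integral $F\mapsto\int_GF(\gamma)\gamma u\,d\gamma$. By (\ref{energy}), for $f$ of finite energy we may therefore define
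$$b_f(x)=\int_G\bigl(f(\gamma^{-1}x)-f(\gamma^{-1}o)\bigr)\,\gamma u\,d\gamma .$$
Then $b_f\in Z(M)$, and for each $x$ the vector $b_f(x)$ depends linearly and continuously on $df\in\ell^2(E)$. When $f$ is the indicator function $1_S$ of a cut, we write $b_S$.

\begin{Prop}\label{cuts}
The cocycles $b_S$, for $S$ a cut, span $Z(M)$.
\end{Prop}

\begin{proof}
Let $b\in Z(M)$ and put $f(x)=\langle b(x),u\rangle$. This function is $K$-invariant, and
$$f(\gamma^{-1}x)-f(\gamma^{-1}o)=\langle b(x),\gamma u\rangle .$$
So $f$ has finite energy by (\ref{energy}). By Schur orthogonality $b_f=\kappa b$ for a constant $\kappa>0$.

Every edge has the form $e=\gamma\cdot(o,x)$ with $x$ a neighbour of $o$, and then $df(e)=\langle\gamma b(x),u\rangle$. The vectors $b(x)$ and $u$ lie in $M^{K_1}$. The $K$-orbit of $e$ depends only on $x$ and $K_1\gamma K_1$. Theorem \ref{summable} thus gives
\begin{equation}\label{ellone}
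\sum_{e\in K\backslash E}|df(e)|<\infty .
\end{equation}

Let $h$ be the real or the imaginary part of $f$, and put $S_t=\{h>t\}$. Let $n(t)$ be the number of $K$-orbits of edges with exactly one endpoint in $S_t$. By (\ref{ellone}),
$$\int_\R n(t)\,dt=\sum_{e\in K\backslash E}|dh(e)|<\infty .$$
The $K$-orbits are finite. So for almost every $t$ the set $S_t$ is a cut, or is $\emptyset$ or $V$.

For a cut $S$, let $a_S$ be the Lebesgue measure of $\{t:S_t=S\}$. For each edge $e$,
$$dh(e)=\int_\R d1_{S_t}(e)\,dt=\sum_S a_S\,d1_S(e),$$
and all non-zero terms have the sign of $dh(e)$. So the $a_S$ are finite, and the partial sums are dominated by $|dh|$. The series therefore converges in $\ell^2(E)$. It follows that $b=\kappa^{-1}b_f$ is in the closure of the span of the $b_S$. This span is closed because $Z(M)$ is finite-dimensional.
\end{proof}

The passage from square-summable to summable gradients is familiar for networks of finite total resistance; see Georgakopoulos \cite{Ge}.

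\subsection{The tree}

\begin{proof}[Proof of Theorem \ref{stallings}]
By Proposition \ref{cuts} there are finitely many cuts $S_1,\dots,S_k$ whose cocycles span $Z(M)$. A theorem of Dicks and Dunwoody \cite[II.2.20]{DD} provides a $G$-invariant nested family $\mathcal S$ of cuts, closed under complementation, such that each $S_i$ is a finite Boolean combination of members of $\mathcal S$. Nested means that for $S,S'\in\mathcal S$ one of the four intersections of $S$ or $V\setminus S$ with $S'$ or $V\setminus S'$ is empty.

We keep only the finitely many orbits in $\mathcal S$ that are needed. Since $G$ acts properly on $X$, any two vertices are then separated by finitely many members of $\mathcal S$. So there is a $G$-tree $\cT$ with oriented edge set $\mathcal S$, and an equivariant map $\nu$ from $V$ to the vertices of $\cT$, such that each $S\in\mathcal S$ is the preimage of the half-tree that it defines \cite[II.1]{DD}.

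A finite Boolean combination of half-trees has finite edge boundary. Its indicator function is therefore a constant plus a linear combination of indicator functions of half-trees. Consequently the $b_S$ with $S\in\mathcal S$ span $Z(M)$.

Subdivide $\cT$ barycentrically to remove inversions. For $S\in\mathcal S$, let $e$ be the half-edge on the side of $S$, oriented towards that side. Then $G_e=G_S$ is compact and open. Put $\omega_e=\int_{G_e}\gamma u\,d\gamma\in M^{G_e}$. We have
$$b_S(go)=\sum_{\gamma\in G/G_e}\bigl(1_{\gamma S}(go)-1_{\gamma S}(o)\bigr)\,\gamma\omega_e=\int_{\nu(o)}^{g\nu(o)}\omega,$$
where $\omega$ is the equivariant 1-form supported on the orbit of $e$ with value $\omega_e$ at $e$. So $[b_S]$ is in the image of $\partial$, and $\partial$ is onto.

If $H^1(G,M)\neq0$, then one of these $b_S$ is unbounded. Collapse all edges outside the orbit of the corresponding $e$. The resulting tree has one orbit of edges and no fixed vertex, so $G$ splits over $G_e$.
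\end{proof}

\begin{Ex}
The vertex groups in Theorem \ref{stallings} need not be compact. Let $G$ be the type-preserving automorphism group of a regular right-angled building with Weyl group $(D_\infty\times D_\infty)*\Z/2$. Then $G=A*_CB$, where $C$ stabilizes a chamber and $A,B$ stabilize residues. For large thickness the Steinberg module $M$ is a discrete series. It has $M^C\neq0$ and $M^A=M^B=0$, so $H^1(G,M)\neq0$ by (\ref{MV}). But the building contains Euclidean planes, so $G$ has no proper cocompact action on a tree.
\end{Ex}

\section{The first $L^2$-Betti number}\label{Betti}

From now on $G$ is compactly generated and unimodular. Soficity is assumed only where it is mentioned.

\subsection{Reduction to totally disconnected groups}

Let $W$ be a compact normal subgroup. Every cocycle is cohomologous to one that vanishes on $W$, and such a cocycle takes its values in $M^W$. So passing to $G/W$ changes neither $\hat G_1$ nor the positivity of $\beta^1$. The next lemma combines known results.

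\begin{Lem}\label{Lie}
If $\beta^1(G)>0$ and $G^\circ$ is not compact, then $G$ is $\PSL_2(\R)$ or $\PGL_2(\R)$ modulo a compact normal subgroup.
\end{Lem}

\begin{proof}
The $L^2$-Betti numbers of a unimodular group with non-compact amenable radical vanish \cite{KPV}. So the amenable radical of $G$ is compact, and we may assume that it is trivial. By \cite[Theorem 3.3.3]{BM}, $G$ then has an open subgroup of finite index of the form $L\times D$. Here $L=G^\circ\neq1$ is a semisimple Lie group with trivial centre and no compact factor, and $D$ is totally disconnected. This subgroup also has $\beta^1>0$.

By Shalom's product formula \cite[Theorem 3.1]{Sh}, a product of two non-compact, compactly generated groups has no reduced 1-cohomology in its regular representation. So $L$ is simple and $D$ is compact. The centralizer of $L$ is then compact and normal in $G$, hence trivial. Thus $L\leq G\leq\Aut(L)$.

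Since $\beta^1(L)>0$, the symmetric space of $L$ carries a non-zero harmonic $L^2$-form of degree $1$. Non-zero harmonic $L^2$-forms occur only in the middle dimension \cite{Bo}. So $L=\PSL_2(\R)$, whose automorphism group is $\PGL_2(\R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
A discrete series is a direct summand of $L^2(G)$, so $\beta^1(G)>0$. If $G^\circ$ is not compact, apply Lemma \ref{Lie}. Otherwise apply Theorem \ref{stallings} to $G/G^\circ$.
\end{proof}

\subsection{Harmonic functions of finite energy}

For the rest of this section $G$ is totally disconnected with $\beta^1(G)>0$, and $X$ is any Cayley-Abels graph. Let $\cD$ be the space of harmonic functions of finite energy on $X$, modulo constants, with norm $\|df\|_2$. It is a submodule of $\ell^2(E)$, hence of a finite multiple of $L^2(G)$.

The group $G$ is not amenable \cite{KPV}, so the Laplacian of $X$ is invertible on $\ell^2(V)$ \cite{SW}. Hence every function of finite energy is uniquely the sum of a function in $\ell^2(V)$ and a harmonic function of finite energy. This gives an isomorphism of $G$-modules
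\begin{equation}\label{royden}
\cD\;\cong\;\{f: df\in\ell^2(E)\}\big/\bigl(\ell^2(V)\oplus\CC\bigr).
\end{equation}

\begin{Prop}\label{decomposition}
The module $\cD$ is non-zero. Its irreducible submodules are discrete series, belong to $\hat G_1$, and have finite multiplicity in $\cD$. If $\hat G_1$ is countable, then $\cD$ is a direct sum of irreducible submodules.
\end{Prop}

\begin{proof}
Let $\Omega$ be the compact, open, symmetric set of those $g$ for which $go$ is adjacent to $o$. Give $Z(M)$ the Hilbert norm of $L^2(\Omega,M)$. Call $b\in Z(M)$ \emph{harmonic} if the $K$-fixed vector $\int_\Omega b(go)\,dg$ is zero. By unimodularity, for all $m\in M$,
$$\int_\Omega\langle b(go),gm-m\rangle\,dg=-2\Bigl\langle\int_\Omega b(go)\,dg,\;m\Bigr\rangle .$$
So a harmonic $b$ is orthogonal to all coboundaries, and an element orthogonal to the coboundaries lying in $Z(M)$ is harmonic. Thus $\Hr(G,M)\neq0$ if and only if $Z(M)$ contains a non-zero harmonic element.

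Take such an element $b$ for $M=L^2(G)$. For $u\in C_c(G)$, the function $x\mapsto\langle b(x),u\rangle$ is harmonic, and has finite energy by (\ref{energy}). It is non-constant for some $u$. So $\cD\neq0$.

Define $c:V\to\cD$ by $\langle f,c(x)\rangle=f(x)-f(o)$. Then $c$ is a harmonic element of $Z(\cD)$, and its values span a dense subspace. Let $M\subset\cD$ be irreducible. It is a discrete series, since $\cD$ embeds in a multiple of $L^2(G)$. The projection of $c$ to $M$ is harmonic and non-zero, so $M\in\hat G_1$. Composition with $c$ embeds the space of intertwiners $\cD\to M$ into the finite-dimensional space $Z(M)$. So $M$ has finite multiplicity.

Finally, write $\cD$ as a direct integral $\int^\oplus M_t\,d\mu(t)$ of irreducible modules \cite[\S 8]{Di}, and decompose $c(x)=(c_t(x))_t$. For almost every $t$, the map $c_t$ is harmonic and satisfies the cocycle identity for $g$ in a countable dense subgroup. By continuity it satisfies it for all $g$. Moreover $c_t\neq0$ almost everywhere, because the values of $c$ span a dense subspace. So almost every $M_t$ is in $\hat G_1$. If $\hat G_1$ is countable, the direct integral is a direct sum of multiples of its members.
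\end{proof}

Together with Theorem \ref{stallings}, this has the following consequence.

\begin{Cor}
If $G$ is sofic and $X$ has one end, then $\cD$ has no irreducible submodule.\hfill$\square$
\end{Cor}

When $\cD$ is admissible, a splitting can be found without soficity. The use of harmonic functions to study ends goes back to Gromov's proof of Stallings' theorem; see \cite{Ka}.

\begin{Prop}\label{ends}
If $\cD$ is admissible, then $G$ splits over a compact open subgroup.
\end{Prop}

\begin{proof}
Choose a compact open subgroup $U$ with $\cD^U\neq0$. There is then a real, non-constant, $U$-invariant harmonic function $f$ of finite energy. Let $\Lambda\subset[-\infty,\infty]$ be the set of accumulation values of $f$ at infinity.

Let $t_1,\dots,t_k$ be distinct real points of $\Lambda$. Choose Lipschitz functions $\phi_i$ on $\R$ with $\phi_i(t_j)=\delta_{ij}$. The functions $\phi_i\circ f$ are $U$-invariant and have finite energy. They are linearly independent modulo $\ell^2(V)$, because functions in $\ell^2(V)$ vanish at infinity. By (\ref{royden}) we get $k\leq\dim\cD^U+1$. So $\Lambda$ is finite.

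If $\Lambda$ were a single point, $f$ would attain its maximum or its minimum, and would be constant. So there is an interval $[s,s']$, with $s<s'$, that misses $\Lambda$ and separates two of its points. Only finitely many vertices satisfy $f\in[s,s']$, and only finitely many edges satisfy $|df|>s'-s$. Therefore $\{f>s\}$ is a cut, and both its sides are infinite.

Thus $X$ has more than one end. By Abels' version of Stallings' theorem \cite{Ab,KM}, $G$ splits over a compact open subgroup.
\end{proof}

\section{Splittings and large groups of tree automorphisms}\label{Large}

In Sections \ref{Vertex} and \ref{Boundary} we assume that $G$ is totally disconnected, that $\beta^1(G)>0$, that $\hat G_1$ is countable, and that $G$ splits over a compact open subgroup $C$.

Let $\cT$ be the Bass-Serre tree of the splitting. Let $e_0$ be an edge with stabilizer $C$, and let $A$ and $B$ be the stabilizers of its endpoints $v_A$ and $v_B$. Using a $G$-invariant orientation, we identify $\ell^2(G/C)$ with the space of square-summable 1-forms on $\cT$. We use the notation of Section \ref{Hecke} with $U=C$.

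Take a Cayley-Abels graph $X$ with $K=C$, and put $\nu(gC)=gv_A$. The map $\nu$ sends edges of $X$ to paths of bounded length. As $C$ is compact, each edge of $\cT$ lies on a bounded number of these paths. So for a function $\phi$ on the vertices of $\cT$, the energy of $\phi\circ\nu$ is at most a constant times that of $\phi$. By (\ref{royden}) we obtain a bounded intertwiner
$$\Phi:\ell^2(G/C)\to\cD,\qquad d\phi\mapsto[\phi\circ\nu].$$

\subsection{The vertex groups}\label{Vertex}

\begin{Lem}\label{compact}
The groups $A$ and $B$ are compact.
\end{Lem}

\begin{proof}
By symmetry it is enough to treat $A$. Suppose that it is not compact. Then $A\neq C$. Also $B\neq C$, because either the splitting is a non-trivial amalgam or $B$ is conjugate to $A$.

Let $\cN_A$ and $\cN_B$ be the von Neumann subalgebras of $\cN$ generated by the $T_w$ with $w\subset A$ and $w\subset B$ respectively. Both have dimension at least $2$. An alternating product of elements of $A\setminus C$ and $B\setminus C$ never lies in $C$. Hence $\cN_A$ and $\cN_B$ are freely independent with respect to $\tau$.

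Choose projections $r\in\cN_A$ and $q\in\cN_B$, both different from $0$ and $1$. If $B$ is compact, we take $q=1-p_B$, where $p_B\in\cN_B$ is the projection onto the functions that are constant on each set $gB/C$.

\medskip
{\bf Claim:} $\Phi$ is injective on the range of $q$.

Suppose that $\Phi(d\phi)=0$. Then $\phi\circ\nu$ differs from a constant by a function in $\ell^2(V)$. The fibres of $\nu$ are infinite, so $\phi$ is constant on the orbit $Gv_A$. If $v_B\in Gv_A$, then $d\phi=0$. Otherwise all neighbours of $gv_B$ lie in $Gv_A$, so $d\phi$ is constant on each set $gB/C$. This forces $d\phi=0$ if $B$ is not compact, and $d\phi=p_B\,d\phi$ if $B$ is compact. The claim follows.

\medskip
By polar decomposition, the range of $q$ embeds in $\cD$. By Proposition \ref{decomposition} it is a direct sum of irreducible modules. Its commutant $q\cN q$ is finite, so it is a direct sum of matrix algebras. Hence $qrq$ has pure point spectrum.

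On the other hand, $q$ and $r$ are free projections with traces in $(0,1)$. By Voiculescu's computation \cite[Example 3.6.7]{VDN}, the spectral measure of $qrq$ has a non-zero absolutely continuous part. This is a contradiction.
\end{proof}

\subsection{The action on the boundary}\label{Boundary}

By Lemma \ref{compact}, the tree $\cT$ is locally finite and $G$ acts properly on it. Put $n_0=[A:C][B:C]$. The next lemma is an analogue for Hecke algebras of Linnell's integrality theorem for free groups \cite{Li}. The proof is an index formula in the spirit of Aomoto \cite{Ao}.

\begin{Lem}\label{finite}
At most $n_0$ discrete series of $G$ have a non-zero $C$-fixed vector.
\end{Lem}

\begin{proof}
Let $T\in\CC\otimes R_C$, and let $P$ be the projection onto $\ker T\subset\ell^2(G/C)$. We first show that $n_0\tau(P)\in\Z$.

For an oriented edge $\epsilon$ of $\cT$, let $P_\epsilon$ be the projection onto those elements of $\ker T$ that are supported on the edges lying strictly beyond $\epsilon$. For a vertex $v$, and for an edge $e$ with orientations $\epsilon$ and $\bar\epsilon$, define projections
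$$Q_v=P-\sum_{\epsilon\text{ issuing from }v}P_\epsilon,\qquad Q_e=P-P_\epsilon-P_{\bar\epsilon}.$$
These have finite rank. Indeed $T$ has finite propagation. So if an element of $\ker T$ vanishes on a sufficiently large ball around $v$ or $e$, its restriction to each of the half-trees involved is again in $\ker T$.

Let $Y$ be a finite subtree containing $e_0$. It has one more vertex than it has edges, so
$$\sum_{v\in Y}Q_v-\sum_{e\in Y}Q_e=P-\sum_{\epsilon\text{ leaving }Y}P_\epsilon .$$
The diagonal entry of the right-hand side at $e_0$ is $\tau(P)$. For a vertex or edge $x$ of $\cT$, unimodularity gives
$$\sum_{x'\in Gx}Q_{x'}(e_0,e_0)=\frac1{\vol(G_x)}\int_GQ_x(g^{-1}e_0,g^{-1}e_0)\,dg=\frac{\vol(C)}{\vol(G_x)}\,\mathrm{rank}\,Q_x .$$
Let $Y$ exhaust $\cT$. We obtain
$$\tau(P)=\sum_{v}\frac{\mathrm{rank}\,Q_v}{[G_v:C]}-\mathrm{rank}\,Q_{e_0}\;\in\;\frac1{n_0}\Z,$$
where $v$ runs over representatives in $\{v_A,v_B\}$ of the vertex orbits.

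The same conclusion holds for the joint kernel of finitely many operators $T_i$, which is the kernel of $\sum T_i^*T_i$. By taking a decreasing limit, it holds for the joint kernel of any family in $\CC\otimes R_C$.

Now let $M$ be a discrete series with $M^C\neq0$, and let $J$ be the kernel of $\rho$ in $\CC\otimes R_C$. The projection $z_M$ onto the joint kernel of $J$ is central, and $\rho(z_M)=1$. The algebra $\cN z_M$ is a quotient of $(\CC\otimes R_C)/J\cong B(M^C)$, so it is the simple summand of $\cN$ attached to $M$. Distinct discrete series therefore give orthogonal projections $z_M$, each of trace at least $1/n_0$.
\end{proof}

\begin{Prop}\label{transitive}
The group $G$ acts transitively on $\partial\cT$, and satisfies condition (b) of Theorem \ref{converse}.
\end{Prop}

\begin{proof}
The vertex groups are compact, so by (\ref{MV}) every member of $\hat G_1$ has a non-zero $C$-fixed vector. By Lemma \ref{finite} and Proposition \ref{decomposition}, $\cD$ is a finite direct sum of discrete series. In particular $\dim\cD^C<\infty$.

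Suppose that $C$ has $k$ distinct orbits in $\partial\cT$. They are compact. So for large $n$, the half-trees at distance $n$ from $e_0$ that point away from $e_0$ fall into at least $k$ orbits under $C$. The union of the half-trees in one such orbit pulls back under $\nu$ to an infinite $C$-invariant subset of $V$ with finite edge boundary. These subsets are pairwise disjoint. By (\ref{royden}) we get $k\leq\dim\cD^C+1$.

So $C$ has finitely many orbits in $\partial\cT$, and every $G$-orbit in $\partial\cT$ is closed. Since $G$ is non-amenable and acts properly, the action is non-elementary. Hence the closure of every orbit contains the limit set. By cocompactness the limit set is $\partial\cT$. This proves transitivity.

The kernel $W$ of the action is compact, and $G/W$ is a closed non-compact subgroup of $\Aut(\cT)$. The tree $\cT$ is regular or bi-regular, has no leaves, and is not a line. Erasing its vertices of valency $2$, if there are any, gives a tree as in (b).
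\end{proof}

\subsection{Proof of Theorem \ref{converse}}

\begin{proof}
Assume (b). We may suppose that $W$ is trivial. For $\PSL_2(\R)$, the set $\hat G_1$ is finite by \cite{De}. For $\PGL_2(\R)$, restriction to the index two subgroup $\PSL_2(\R)$ is injective on $H^1$. So every member of $\hat G_1$ occurs in a module induced from one of Delorme's two representations, and there are finitely many of these. In the case of a tree, $\hat G_1$ is finite by Nebbia's theorem (\cite{Ne}, or \cite[Section 6]{FV}). So (b) implies (a). Clearly (a) implies (c).

For the converse implications, Lemma \ref{Lie} lets us assume that $G^\circ$ is compact, and then that $G$ is totally disconnected. Since $\hat G_1$ is countable under either (a) or (c), Proposition \ref{transitive} reduces the proof of (b) to finding a splitting over a compact open subgroup.

If (a) holds, then by Proposition \ref{decomposition} the module $\cD$ is a finite direct sum of discrete series. It is therefore admissible, and Proposition \ref{ends} gives the splitting.

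If (c) holds and $G$ is sofic, then by Proposition \ref{decomposition} the module $\cD$ contains a discrete series belonging to $\hat G_1$. Theorem \ref{stallings} gives the splitting. In the remaining case the splitting is part of the hypothesis.
\end{proof}

\begin{remark}
Condition (c) is also equivalent to (a) and (b) when $G$ is totally disconnected and has a word-hyperbolic cocompact lattice $\Gamma$, sofic or not. By Bunina, Miasnikov and Muliarchyk \cite[Corollary B.1]{BMM}, the kernel dimensions of matrices over $\CC\Gamma$ have a common denominator. The last two paragraphs of the proof of Lemma \ref{finite} then show that only finitely many discrete series have a non-zero $K_1$-fixed vector. Every member of $\hat G_1$ has such a vector. So under (c) the module $\cD$ is admissible, and Propositions \ref{ends} and \ref{transitive} apply.
\end{remark}

\end{document}
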